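\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem*{maincor}{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\K{\mathcal K}
\def\tf{\tilde f}
\DeclareMathOperator{\supp}{supp}

\title[Nielsen--Thurston classification on infinite surfaces]{A Nielsen--Thurston classification for quasiconformal mapping classes of infinite surfaces: geodesic currents}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a hyperbolic surface of the first kind and of arbitrary topological type. We prove that every quasiconformal mapping class of $X$ is an isometry of some hyperbolic metric, or is reducible, or preserves a filling pair of measured laminations which it scales by $\lambda$ and $1/\lambda$ for some $\lambda>1$. For an irreducible class, the supports of this pair are the only minimal invariant laminations, and $\lambda$ is the growth rate of all intersection numbers. We also show that a group of mapping classes is realized by hyperbolic isometries if and only if it preserves a filling geodesic current.
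\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a complete oriented hyperbolic surface without boundary. When $X$ is closed, Thurston \cite{Th} added the projective measured laminations to the Teichm\"uller space $T(X)$ in order to classify mapping classes. Each class has a fixed point in the resulting ball, and the fixed point shows that the class is periodic, reducible or pseudo-Anosov. Bonahon \cite{Bo} described this boundary by means of geodesic currents. \v Sari\'c \cite{Sar}, and then Bonahon and \v Sari\'c \cite{BS}, used currents to attach a boundary $PML_{bdd}(X)$ to $T(X)$ for every $X$, and proved that the quasiconformal mapping class group $MCG_{qc}(X)$ acts on the union. We take up the question of fixed points and of classification.

The union $T(X)\cup PML_{bdd}(X)$ is not compact, and fixed points need not exist in it. For example, the circle homeomorphism $x\mapsto x+\theta-\frac1{2\pi}\sin 2\pi x$ is quasisymmetric. Choose $\theta$ so that the rotation number is irrational of unbounded type. The map is then conjugate to a rotation \cite{Yo}, so it preserves no lamination. The conjugacy is not quasisymmetric, by the Herman--\'Swi\k atek theorem \cite{Pe}, so the map fixes no point of $T(\H)$. We therefore allow all complete hyperbolic metrics, and likewise all locally finite measured laminations.

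From now on $X=\H/\Gamma$ is \emph{of the first kind}, meaning that the limit set of $\Gamma$ is $S^1$. Every orientable surface with non-abelian fundamental group has such a metric. Homeomorphisms preserve orientation, geodesics are complete, and laminations are non-empty. For a homeomorphism $f$ of $X$ and closed geodesics $\alpha,\beta$, put
$$\lambda(\alpha,\beta)=\limsup_{n\to\infty}\big(1+i(f^n\alpha,\beta)\big)^{1/n}.$$
We say that $f$ has \emph{finite growth} if all these numbers are finite. This holds whenever $f$ is isotopic to a map that is quasiconformal for $X$, or for any other conformal structure on the surface.

We call $f$ \emph{isometric} if it is isotopic to an isometry of some complete hyperbolic metric. We call $f$ \emph{reducible} if one of the following holds.
\begin{itemize}
\item[(R1)] There is an $f$-invariant geodesic lamination which some closed geodesic does not cross.
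\item[(R2)] There are measured laminations $\nu^+,\nu^-$, possibly equal, which do not cross each other and satisfy $f\nu^\pm=t^\pm\nu^\pm$ with $t^+\ge1\ge t^-$.
\end{itemize}
On a closed surface this is the classical notion. Condition (R2) is modelled on a Dehn twist, for which one lamination attracts curves in both directions of time.

\begin{mainthm}\label{thm:class}
Let $f$ be a quasiconformal mapping class of $X$, or more generally a mapping class of finite growth. Then $f$ is isometric, or reducible, or pseudo-Anosov in the following sense: there are $\lambda>1$ and measured laminations $\mu^+,\mu^-$ such that
$$f\mu^+=\lambda\mu^+,\qquad f\mu^-=\lambda^{-1}\mu^-,$$
and every geodesic of $X$ crosses $\mu^+$ or $\mu^-$.
\end{mainthm}

In the last case the supports and the factor are canonical, and they govern the dynamics of $f$.

\begin{mainthm}\label{thm:pA}
Let $f$ have finite growth and be neither isometric nor reducible. Then $\lambda$ and $\mu^\pm$ can be chosen so that the following hold, where $\Lambda^\pm=\supp\mu^\pm$.
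\begin{enumerate}
\item $\lambda(\alpha,\beta)=\lambda$ for all closed geodesics $\alpha,\beta$.
\item For every closed geodesic $\alpha$, the geodesics on which $f^n\alpha$ accumulates with unbounded multiplicity as $n\to\pm\infty$ are exactly the leaves of $\Lambda^\pm$.
\item Every invariant geodesic lamination contains $\Lambda^+$ or $\Lambda^-$.
\item If $\nu$ is a measured lamination with $f\nu=t\nu$, then either $t\ge\lambda$ and $\supp\nu\supset\Lambda^+$, or $t\le1/\lambda$ and $\supp\nu\supset\Lambda^-$.
\item If $f\in MCG_{qc}(X)$ and $Y\in T(X)$, then the suitably rescaled Liouville currents of $f^nY$, $n\ge0$, are relatively compact in the weak* topology. Every limit as $n\to\infty$ is a measured lamination whose support contains $\Lambda^+$.
\end{enumerate}
\end{mainthm}

Behind both results is a fixed point theorem. A family of geodesics \emph{fills} if every geodesic crosses one of its members, and a current fills if its support does. We call $f$ \emph{cofinite} if the iterates $f^nc$, $n\in\Z$, of some finite union $c$ of closed geodesics fill. Any mapping class becomes cofinite on the subsurface filled by such an orbit (Proposition \ref{prop:sub}).

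\begin{mainthm}\label{thm:fix}
Let $f$ be cofinite and of finite growth, and put $\lambda=\lambda(c,c)$.
\begin{enumerate}
\item If $\lambda=1$, then $f$ is isometric or preserves a measured lamination.
\item If $\lambda>1$, there are measured laminations $\mu^\pm$ with $f\mu^\pm=\lambda^{\pm1}\mu^\pm$.
\item Every invariant geodesic lamination contains the support of a measured lamination $\nu$ with $f\nu=t\nu$ for some $t\in[1/\lambda,\lambda]$.
\end{enumerate}
\end{mainthm}

The isometric case comes from a Nielsen realization theorem for arbitrary groups.

\begin{mainthm}\label{thm:nielsen}
A group of mapping classes of $X$ is realized by isometries of a complete hyperbolic metric of the first kind if and only if it preserves a filling geodesic current.
\end{mainthm}

One consequence needs no hypothesis on $f$ at all.

\begin{maincor}
Every mapping class of $X$ is isometric or preserves a geodesic lamination.
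\end{maincor}

To our knowledge, earlier classifications on infinite surfaces concern special kinds of maps. Handel--Miller theory treats end-periodic maps \cite{CCF}. Bestvina, Fanoni and Tao \cite{BFT} decompose maps whose intersection numbers $i(f^n\alpha,\beta)$ stay bounded, under a further finiteness condition. Basmajian and Chandran \cite{BC} sort mapping classes according to the structures for which they are quasiconformal. Examples with filling pairs of projectively invariant foliations were built by Hooper \cite{Ho} and by Morales and Valdez \cite{MV}. Nielsen realization for finite groups is due to Kerckhoff \cite{Ke} in finite type and to Afton, Calegari, Chen and Lyman \cite{ACCL} in infinite type. Markovic \cite{Ma} proved it for uniformly quasisymmetric groups.

Our substitute for compactness is a Harnack inequality along a filling orbit. Several other ingredients are borrowed. The use of the constancy of $i(f^nc,f^{n+k}c)$ in $n$ goes back to Casson and Bleiler \cite{CB}. The weighted sums over orbits are in the spirit of Patterson \cite{Pa} and of the theory of infinite positive matrices \cite{VJ}. Transverse measures are obtained from long leaf segments as in Plante \cite{Pl}. Lemma \ref{lem:hull} is a standard convex hull argument; compare \cite{BIPP}.

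\begin{remark}
The pseudo-Anosov conclusion is in the form given in \cite{CB}, in terms of laminations. We do not construct an invariant flat metric; for the realization of pairs with finite Dirichlet integral see \cite{SS}. We do not claim that the measures $\mu^\pm$ are bounded or unique, or that reducible classes have a canonical decomposition. For classes of infinite growth, the Corollary gives only an unmeasured lamination.
\end{remark}

\section{Mapping classes, currents and laminations}

A homeomorphism between surfaces of the first kind lifts to a map that extends to a homeomorphism of the circles at infinity (cf. \cite{CC}, \cite{Sar2}). Fix such an extension $\tf:S^1\to S^1$ of $f$. It normalizes $\Gamma$, and we put
$$\Pi=\bigcup_{k\in\Z}\Gamma\tf^k .$$
This group acts on the space $G$ of unoriented geodesics of $\H$. Two geodesics \emph{cross} if their endpoints are linked. Crossing is an open and $\Pi$-invariant relation. For disjoint closed arcs $A,B\subset S^1$, the \emph{box} $A\times B$ is the compact set of geodesics joining $A$ to $B$. A \emph{geodesic lamination} is a closed $\Gamma$-invariant subset of $G$ in which no two members cross. It is \emph{invariant} if it is preserved by $\Pi$.

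A \emph{current} is a $\Gamma$-invariant Radon measure on $G$, and currents carry the weak* topology. A \emph{measured lamination} is a non-zero current supported on a geodesic lamination. A finite union of closed geodesics is identified with the counting measure on its lifts. Every element of $\Gamma\tf^k$ pushes a current $\nu$ forward to the same current, denoted $f^k\nu$.

The intersection number $i(\nu,\nu')\in[0,\infty]$ is the $\nu\times\nu'$-mass of the set of crossing pairs modulo $\Gamma$ (cf. \cite{Bo}). It is symmetric and $f$-invariant. For a closed geodesic $\beta$, the number $i(\nu,\beta)$ is the mass of the geodesics crossing a fundamental segment of a lift of $\beta$. These geodesics lie in a compact set $\K_\beta\subset G$, so
\begin{equation}\label{eq:compactcurve}
i(\nu,\beta)\le\nu(\K_\beta)<\infty .
\end{equation}

Call open sets $U,V\subset G$ \emph{transverse} if each member of $U$ crosses each member of $V$ inside one ball that embeds in $X$. Any two crossing geodesics have transverse neighborhoods, and for transverse sets
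\begin{equation}\label{eq:cross}
i(\nu,\nu')\ge\nu(U)\,\nu'(V).
\end{equation}

Suppose that $f$ is $K$-quasiconformal for a conformal structure $Y$. Wolpert's inequality \cite{Wo} gives $\ell_Y(f^n\alpha)\le K^n\ell_Y(\alpha)$ for hyperbolic lengths. Since $i(\,\cdot\,,\beta)\le C_\beta\,\ell_Y(\,\cdot\,)$, the map $f$ has finite growth.

A family of geodesics is \emph{connected} if any two members are joined by a finite chain of members in which consecutive ones cross.

\begin{lemma}\label{lem:hull}
\begin{enumerate}
\item Let $\mathcal C$ be a connected family. If both open arcs bounded by a geodesic $\ell$ contain endpoints of members of $\mathcal C$, then $\ell$ crosses a member of $\mathcal C$.
\item Let $\mathcal A\subset G$ be non-empty and $\Pi$-invariant. If $\mathcal A$ does not fill, then some invariant geodesic lamination crosses no member of $\mathcal A$.
\end{enumerate}
\end{lemma}

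\begin{proof}
(1) Otherwise each member lies in one of the two closed half-planes bounded by $\ell$, and each half-plane contains a member other than $\ell$. No chain can join these two members.

(2) Let $\mathcal A^\perp$ be the set of geodesics crossing no member of $\mathcal A$. Let $\Sigma$ be the set of members of $\mathcal A^\perp$ which cross no member of $\mathcal A^\perp$. It is closed and $\Pi$-invariant, and its members do not cross. We show that it is not empty.

Take a maximal connected subfamily $\mathcal C$ of $\mathcal A$. Its endpoints are not dense in $S^1$, since otherwise $\mathcal C$ would fill by (1). Let $b$ be the geodesic spanning a component $J$ of the complement of their closure. By (1), a geodesic $\ell$ crossing $b$ crosses a member of $\mathcal C$, so $\ell\notin\mathcal A^\perp$. Also $\ell\notin\mathcal A$, for otherwise $\ell$ would be a member of $\mathcal C$ with an endpoint in $J$. Hence $b\in\Sigma$.
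\end{proof}

\section{Filling orbits and growth}

Let $f$ be cofinite, and let $c$ be a finite union of closed geodesics whose iterates fill. Every geodesic has a $\Pi$-translate in the compact set $\K_c$. Fix a continuous, compactly supported $\psi\ge0$ on $G$ with $\psi=1$ on $\K_c$, and put
$$\varphi(\nu)=\int\psi\,d\nu,\qquad a_n=i(f^nc,c)=a_{-n},\qquad u_n=\varphi(f^nc),\qquad\lambda=\lambda(c,c).$$
The functional $\varphi$ is linear and weak* continuous. The next lemma is our Harnack inequality.

\begin{lemma}\label{lem:harnack}
For each compact $\K\subset G$ there are $C$ and $N$ such that every $\Gamma$-invariant Borel measure $\nu$ on $G$ satisfies
$$\nu(\K)\le C\sum_{|k|\le N}\varphi(f^k\nu),\qquad \nu(\K)\le C\sum_{|k|\le N}i(f^k\nu,c).$$
\end{lemma}

\begin{proof}
The open sets $\{\psi\circ g>1/2\}$, $g\in\Pi$, cover $G$. Taking a finite subcover of $\K$ gives the first inequality. Each geodesic of $\K$ has a neighborhood whose members cross a fixed compact segment in a lift of some $f^{-k}c$. The mass of this neighborhood is at most a constant times $i(\nu,f^{-k}c)=i(f^k\nu,c)$. A finite subcover gives the second inequality.
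\end{proof}

We record four consequences, using \eqref{eq:compactcurve} as well.
\begin{itemize}
\item[(H1)] A set of currents on which each function $\nu\mapsto\varphi(f^k\nu)$ is bounded is relatively compact. A non-zero current has $\varphi(f^k\nu)>0$ for some $k$.
\item[(H2)] Each of the sequences $a_n$, $u_n$, $u_{-n}$ is bounded by a constant times the sum of any other over a window $|m-n|\le N$. So they have the same upper exponential growth rate $\lambda$, and if one is bounded for $n\ge0$ then all are bounded on $\Z$.
\item[(H3)] If $s>\lambda$ and $\K$ is compact, then $(f^nc)(\K)=O(s^{|n|})$.
\item[(H4)] If the orbits of the closed geodesics $\alpha$ and $\beta$ each fill, then $\lambda(\alpha,\beta)=\lambda$.
\end{itemize}
For (H4), write $\lesssim$ for an inequality up to a constant factor, and let the sums run over bounded windows of indices $k$. Then
$$i(f^n\alpha,\beta)\lesssim\sum i(f^{n+k}\alpha,c)=\sum i(f^{-n-k}c,\alpha)\lesssim\sum a_{n+k}.$$
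Applying the lemma with $\beta$ and then $\alpha$ in place of $c$ gives in the same way $a_n\lesssim\sum i(f^{n+k}\alpha,\beta)$.

The following proposition explains how Theorem \ref{thm:fix} applies to a general mapping class. It is not needed for the other proofs.

\begin{proposition}\label{prop:sub}
Let $f$ be any homeomorphism and $c$ a finite union of closed geodesics. Assume that the geodesics $f^nc$ form a connected family in $X$ which is not a single simple closed geodesic. Let $\mathcal C$ be a maximal connected family of their lifts, and let $\Gamma_c$ be its stabilizer in $\Gamma$. Then $f$ lifts to a homeomorphism of $\H/\Gamma_c$, and the lift is cofinite for any metric of the first kind on this surface.
\end{proposition}

\begin{proof}
The group $\Gamma$ permutes the maximal connected families transitively, so we can choose $\tf$ preserving $\mathcal C$. It then normalizes $\Gamma_c$, and $f$ lifts. The members of $\mathcal C$ are axes of elements of the non-abelian group $\Gamma_c$. They form finitely many orbits under $\langle\Gamma_c,\tf\rangle$, and each crosses another one.

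Crossing of axes is a topological property of the corresponding closed curves. So in a metric of the first kind on $\H/\Gamma_c$, the same elements have axes forming a connected $\Gamma_c$-invariant family. Its endpoints are dense in the circle, and it fills by Lemma \ref{lem:hull}(1).
\end{proof}

\section{Projectively invariant currents}

In this section and the next, $f$ is cofinite and $\lambda<\infty$.

\begin{lemma}\label{lem:eigen}
Let $0<t_1\le t_2$, and let $\nu$ be a non-zero current with
$$\varphi(f^k\nu)\le C\max(t_1^k,t_2^k)\qquad(k\in\Z).$$
Let $Z$ be the closure of $\bigcup_k\supp f^k\nu$. Then there is a non-zero current $\mu$ supported in $Z$ with $f\mu=t\mu$ for some $t\in[t_1,t_2]$.
\end{lemma}

\begin{proof}
For $0<a<t_1$ and $b>t_2$, let $P(a,b)$ be the set of currents $\mu$ supported in $Z$ such that $\varphi(\mu)=1$ and $a\mu\le f\mu\le b\mu$. It is convex and closed, and it is compact by (H1). By (H1) again, the series
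$$\sum_{k\ge0}b^{-k}f^k\nu+\sum_{k<0}a^{-k}f^k\nu$$
converges to a current on which $\varphi$ is positive. Applying $f$ multiplies each coefficient by $a$ or by $b$. So a multiple of this current lies in $P(a,b)$.

The continuous map $\mu\mapsto f\mu/\varphi(f\mu)$ sends $P(a,b)$ to itself. By the Schauder--Tychonoff theorem it has fixed points. The sets of fixed points are compact and decrease as $a\uparrow t_1$ and $b\downarrow t_2$. Any point of their intersection is as required.
\end{proof}

Let $A^+(c)$ be the set of geodesics such that, for every neighborhood $U$, the sequence $(f^nc)(U)$, $n\ge0$, is unbounded. This is the set described in Theorem \ref{thm:pA}(2). It is closed and $\Pi$-invariant. Define $A^-(c)$ in the same way with $n\le0$.

\begin{proposition}\label{prop:mu}
If $a_n$ is unbounded, there is a measured lamination $\mu^+$ with $f\mu^+=\lambda\mu^+$ and $\supp\mu^+\subset A^+(c)$. Moreover, every open set $U$ meeting $\supp\mu^+$ satisfies
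\begin{equation}\label{eq:localrate}
\limsup_{n\to\infty}\big((f^nc)(U)\big)^{1/n}\ge\lambda .
\end{equation}
The same statements for $f^{-1}$ give $\mu^-$ with $f\mu^-=\lambda^{-1}\mu^-$.
\end{proposition}

\begin{proof}
We first choose times at which the growth of $u_n$ is regular. Take $s>\lambda$. Take $t=1$ if $\lambda=1$, and $1<t<\lambda$ otherwise. By (H2), $u_n/t^n$ is unbounded for $n\ge0$ and $u_n/s^n\to0$.

Given $j$, choose $p\ge j$ such that $u_p/t^p\ge j$ and $u_p/t^p\ge u_q/t^q$ for $0\le q\le p$. Then choose $n\ge p$ maximizing $u_n/s^n$ over $n\ge p$. We obtain $u_q\le s^{q-n}u_n$ for $q\ge p$. In particular $u_q\le t^{q-n}u_n$ for $p\le q\le n$, and by the choice of $p$ this holds for all $0\le q\le n$. Also $u_n\ge jt^n$.

Letting $j\to\infty$ and $s,t\to\lambda$, we find $n_j\to\infty$ such that
$$u_{n_j}\to\infty,\qquad\liminf_j u_{n_j}^{1/n_j}\ge\lambda,\qquad\limsup_j\frac{u_{n_j+k}}{u_{n_j}}\le\lambda^k\quad(k\in\Z).$$
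By (H1), a subsequence of $f^{n_j}c/u_{n_j}$ converges to a current $\nu$ with $\varphi(\nu)=1$ and $\varphi(f^k\nu)\le\lambda^k$ for all $k$.

For transverse sets $U,V$ and $k,l\in\Z$, inequality \eqref{eq:cross} gives
$$(f^k\nu)(U)\,(f^l\nu)(V)\le\liminf_j\frac{i(f^{n_j+k}c,f^{n_j+l}c)}{u_{n_j}^2}=\lim_j\frac{a_{k-l}}{u_{n_j}^2}=0 .$$
Hence the closure $Z$ of $\bigcup_k\supp f^k\nu$ is a geodesic lamination. Lemma \ref{lem:eigen} with $t_1=t_2=\lambda$ gives $\mu^+$ supported in $Z$.

If an open set $U$ meets $Z$, then $(f^k\nu)(U)>0$ for some $k$. So $(f^{n_j+k}c)(U)\ge\varepsilon u_{n_j}$ for some $\varepsilon>0$ and all large $j$. This proves $Z\subset A^+(c)$ and \eqref{eq:localrate}.
\end{proof}

\section{The fundamental lemma}

The following is Theorem \ref{thm:fix}(3). It turns the topological obstructions of Lemma \ref{lem:hull} into fixed points.

\begin{lemma}\label{lem:fund}
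Every invariant geodesic lamination $\Sigma$ contains the support of a measured lamination $\nu$ with $f\nu=t\nu$ for some $t\in[1/\lambda,\lambda]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:eigen}, it is enough to find a non-zero current $\nu$ supported in $\Sigma$ with
\begin{equation}\label{eq:goal}
\varphi(f^k\nu)\le C\lambda^{|k|}\qquad(k\in\Z).
\end{equation}
We use oriented geodesics in this proof, and forget orientations at the end.

\smallskip
\noindent\textbf{Step 1: segments are currents up to bounded error.}
Let $\Theta$ be the space of pairs $(\ell,z)$, where $\ell$ is a geodesic and $z$ lies in the open arc of $S^1$ to the right of $\ell$. The group $\Pi$ acts on $\Theta$. The subgroup $\Gamma$ acts properly, since $\Theta$ is equivariantly homeomorphic to the unit tangent bundle of $\H$.

A \emph{segment} is a pair $\sigma=(\ell,J)$, where $\ell\in\Sigma$ and $J$ is a compact subarc of the open arc to the right of $\ell$. The group $\Pi$ acts on segments. Fix a continuous choice of a point $\tau(\ell)$ to the right of each geodesic $\ell$, and define
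$$m_\sigma=\sum_{\gamma\in\Gamma,\ \tau(\gamma\ell)\in\gamma J}\delta_{\gamma\ell},\qquad |\sigma|=\int\psi\,dm_\sigma .$$
By properness, $m_\sigma$ is a Radon measure.

Let $\K$ be a compact set of geodesics, and replace $\tau$ over $\K$ by another continuous choice $\tau'$. Suppose that the term of $\gamma$ changes. Then $\gamma$ moves one of the two endpoints of $\sigma$ into the compact subset of $\Theta$ lying between $\tau$ and $\tau'$ over $\K$. The number of elements of $\Gamma$ that move a given point into a given compact set is bounded independently of the point. So $m_\sigma$ changes on $\K$ by an amount bounded independently of $\sigma$.

For $g\in\Pi$, the measure $g_*m_\sigma$ is the measure $m_{g\sigma}$ defined with $g\tau g^{-1}$ in place of $\tau$. Therefore
\begin{equation}\label{eq:almost}
|g_*m_\sigma-m_{g\sigma}|(\K)\le C(g,\K)\qquad\text{for all segments }\sigma .
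\end{equation}
Note also that $m_{\gamma\sigma}=m_\sigma$ for $\gamma\in\Gamma$. The covering used in Lemma \ref{lem:harnack} now gives, with $C$ and $N$ depending only on $\K$,
\begin{equation}\label{eq:segharnack}
m_\sigma(\K)\le C\sum_{|k|\le N}|\tf^k\sigma|+C .
\end{equation}

\smallskip
\noindent\textbf{Step 2: segments grow no faster than closed curves.}
We claim that $|\tf^k\sigma|=O(s^{|k|})$ for each segment $\sigma=(\ell,J)$ and each $s>\lambda$.

Cover $\supp\psi$ by finitely many compact sets $\K'$ with the following property: all members of $\K'$ cross one lift $p$ of some $f^jc$, and have the same endpoint $z$ of $p$ on their right. Over $\K'$ use the constant choice $\tau'=z$. By Step 1,
$$m_{\tf^k\sigma}(\K')\le C+\#\{g\in\Gamma\tf^k:\ g\ell\in\K',\ z\in gJ\}.$$
For each $g$ counted on the right, $g^{-1}p$ is a lift of $f^{j-k}c$ which crosses $\ell$ and has an endpoint in $J$. It lies in the box joining $J$ to the closed arc on the left of $\ell$. By (H3), this box contains $O(s^{|k|})$ lifts of $f^{j-k}c$.

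If $g$ and $g'$ give the same lift, then $g'=\gamma g$, where $\gamma\in\Gamma$ stabilizes $p$ and $\gamma\K'\cap\K'\neq\emptyset$. There are finitely many such $\gamma$, because the stabilizer of $p$ acts properly on the geodesics crossing $p$. The claim follows.

\smallskip
\noindent\textbf{Step 3: passage to the limit.}
Suppose first that $|\sigma|$ is bounded over all segments. Take $\ell\in\Sigma$ and put $\nu=\sum_{\gamma\in\Gamma}\delta_{\gamma\ell}$. The measure $f^k\nu$ is the increasing limit of the measures $m_\sigma$ as $\sigma$ exhausts the leaf $\tf^k\ell$. So $\varphi(f^k\nu)$ is bounded in $k$. By Lemma \ref{lem:harnack}, $\nu$ is a current, and \eqref{eq:goal} holds.

Otherwise take segments with $|\sigma_j|\to\infty$, and numbers $s_j>\lambda$ decreasing to $\lambda$. By Step 2, the quantity $s_j^{-|k|}|\tf^k\sigma_j|$ attains its maximum over $k\in\Z$. Replace $\sigma_j$ by the translate at which it does so. This does not decrease $|\sigma_j|$, and afterwards
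$$|\tf^k\sigma_j|\le s_j^{|k|}|\sigma_j|\qquad(k\in\Z).$$
By \eqref{eq:segharnack}, a subsequence of $m_{\sigma_j}/|\sigma_j|$ converges to a Radon measure $\nu$ supported in $\Sigma$, with $\varphi(\nu)=1$. By \eqref{eq:almost}, $\nu$ is $\Gamma$-invariant and
$$\varphi(f^k\nu)=\lim_j\frac{|\tf^k\sigma_j|}{|\sigma_j|}\le\lambda^{|k|}.\qedhere$$
\end{proof}

\section{Invariant filling currents}

A sequence of circle homeomorphisms is \emph{collapsing} if it converges to a constant, locally uniformly on the complement of one point. We use the convergence group theorem of Tukia \cite{Tu}, Gabai \cite{Ga} and Casson--Jungreis \cite{CJ}: \emph{a group of orientation preserving circle homeomorphisms in which every sequence of distinct elements has a collapsing subsequence is topologically conjugate to a Fuchsian group.}

\begin{proof}[Proof of Theorem \ref{thm:nielsen}]
A group of isometries of a metric of the first kind preserves the Liouville current of that metric. This current has full support, so it fills.

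Conversely, let a group $H$ of mapping classes preserve a filling current. Let $\Pi_H$ be the group of all circle homeomorphisms induced by lifts of elements of $H$. By Lemma \ref{lem:conv} in the Appendix, every sequence in $\Pi_H$ has a subsequence which is collapsing or converges uniformly to a homeomorphism.

We exclude the second possibility for sequences of distinct elements. It would give non-trivial elements $k_n\in\Pi_H$ converging to the identity. For hyperbolic $\gamma\in\Gamma$, the elements $k_n\gamma k_n^{-1}\in\Gamma$ converge to $\gamma$, so they equal $\gamma$ for large $n$. Then $k_n$ fixes both fixed points of $\gamma$. Using two elements with different axes, we find a non-trivial $k\in\Pi_H$ with at least three fixed points. No sequence of powers of $k$ is collapsing. Also, the positive powers of $k$ shrink some arc to a point, so no subsequence of them converges to a homeomorphism. This contradicts Lemma \ref{lem:conv}.

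Hence $h\Pi_Hh^{-1}$ is Fuchsian for some homeomorphism $h$ of $S^1$, which we may take to preserve orientation. The Douady--Earle extension of $h$ \cite{DE} descends to a homeomorphism from $X$ to the surface of the first kind $\H/h\Gamma h^{-1}$. Pull the metric back to $X$. Each element of $H$ induces the same outer automorphism of $\Gamma$ as an isometry of this metric. It is therefore homotopic, and hence isotopic \cite{Ep}, \cite{CC}, to that isometry.
\end{proof}

\section{The classification}

\begin{proof}[Proof of Theorem \ref{thm:fix}]
Part (3) is Lemma \ref{lem:fund}. If $a_n$ is unbounded, Proposition \ref{prop:mu} gives (1) or (2), according to the value of $\lambda$.

Suppose that $a_n$ is bounded. Then $\lambda=1$, and $u_n$ is bounded on $\Z$ by (H2). Lemma \ref{lem:eigen} with $\nu=c$ and $t_1=t_2=1$ gives a non-zero current $m$ with $fm=m$. If $m$ fills, then $f$ is isometric by Theorem \ref{thm:nielsen}. If not, Lemma \ref{lem:hull} applied to $\supp m$ gives an invariant geodesic lamination. By Lemma \ref{lem:fund}, it carries an $f$-invariant measured lamination.
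\end{proof}

\begin{proof}[Proof of the Corollary]
If $f$ is not cofinite, apply Lemma \ref{lem:hull} to the orbit of any closed geodesic. If $f$ is cofinite and $a_n$ is bounded, use the preceding proof.

Otherwise choose $n_j$ with $u_{n_j}\to\infty$. After passing to a subsequence, the probability measures $\psi\cdot(f^{n_j}c)/u_{n_j}$ converge. Let $d$ be a geodesic in the support of the limit. Then $(f^{n_j}c)(U)\to\infty$ for every neighborhood $U$ of $d$.

If $d$ crossed $gd$ for some $g\in\Gamma\tf^k$, then \eqref{eq:cross} would give $a_k=i(f^{n_j+k}c,f^{n_j}c)\to\infty$, which is absurd. So the closure of $\Pi d$ is an invariant geodesic lamination.
\end{proof}

Call a measured lamination $\nu$ with $f\nu=t\nu$ \emph{forward} if $t\ge1$, and \emph{backward} if $t\le1$.

\begin{proof}[Proof of Theorem \ref{thm:class}]
Assume that $f$ is neither isometric nor reducible. Since (R1) fails, Lemma \ref{lem:hull} shows that the orbit of every closed geodesic fills. In particular $f$ is cofinite. Since (R2) fails, $f$ preserves no measured lamination. So $\lambda>1$ by Theorem \ref{thm:fix}(1), and Proposition \ref{prop:mu} gives $\mu^\pm$.

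It remains to prove the following statement.
\begin{equation}\label{eq:pairsfill}
\text{If $\nu^+$ is forward and $\nu^-$ is backward, then $\nu^++\nu^-$ fills.}
\end{equation}
If it did not fill, Lemma \ref{lem:hull} would give an invariant geodesic lamination crossing neither $\nu^+$ nor $\nu^-$. By Lemma \ref{lem:fund}, this lamination carries a measured lamination $\nu$ which is forward or backward. Then one of the pairs $(\nu,\nu^-)$ and $(\nu^+,\nu)$ satisfies (R2), a contradiction.
\end{proof}

\section{Dynamics of a pseudo-Anosov class}

We keep the assumptions and notation of the last proof. Since the orbit of every closed geodesic fills, any closed geodesic may serve as $c$. By (H4), $\lambda$ does not depend on this choice. Each statement below has a counterpart for $f^{-1}$, which we use freely.

\begin{lemma}\label{lem:attract}
If $\nu$ is forward, then $A^+(c)\subset\supp\nu$.
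\end{lemma}

\begin{proof}
Let $f\nu=t\nu$, and let $d\in A^+(c)$. The numbers $i(f^nc,\nu)=t^{-n}i(c,\nu)$ are bounded for $n\ge0$. By \eqref{eq:cross}, $d$ does not cross $\nu$. By \eqref{eq:pairsfill}, $d$ crosses a leaf $e$ of $\mu^-$.

Suppose that $d$ is not a leaf of $\nu$. Then some ball $B\subset\H$ about the point $d\cap e$ is disjoint from all leaves of $\nu$. The geodesics crossing $e$ inside $B$ form a neighborhood of $d$. So there are times $n_j$ and families $\mathcal S_j$ of lifts of $f^{n_j}c$, with $\#\mathcal S_j\to\infty$, whose members cross $e$ inside $B$.

Take $g_j\in\Gamma\tf^{-n_j}$, and put $e_j=g_je$ and $\mathcal S_j'=g_j\mathcal S_j$. Then $e_j$ is a leaf of $\mu^-$, and $\mathcal S_j'$ consists of lifts of $c$ crossing $e_j$. All members of $\mathcal S_j$ meet $B$, and $\supp\nu$ is $\Pi$-invariant. Therefore:
\begin{quote}
$(*)$ for each leaf $\ell$ of $\nu$, the members of $\mathcal S_j'$ that do not cross $\ell$ all lie on the same side of $\ell$.
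\end{quote}

Let $v_j\in e_j$ be a median of the crossing points of the members of $\mathcal S_j'$, counted with multiplicity. We take it to be one of those points, so it lies on a lift of $c$. We can then choose $g_j$ so that $v_j$ stays in a compact set. After passing to a subsequence, $e_j$ converges to a leaf $e_\infty$ of $\mu^-$.

By \eqref{eq:pairsfill}, $e_\infty$ crosses a leaf $\ell$ of $\nu$. For large $j$, the geodesic $e_j$ crosses $\ell$ at a point $w_j$ in a fixed compact set. The geodesics that cross both $\ell$ and $e_j$, or that meet the segment $[v_j,w_j]$, lie in a fixed compact subset of $G$. This subset contains finitely many lifts of $c$. Hence on each side of $\ell$ there are at least $\frac12\#\mathcal S_j-O(1)$ members of $\mathcal S_j'$ that do not cross $\ell$. This contradicts $(*)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:pA}]
Part (1) is (H4).

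(2) Apply Proposition \ref{prop:mu} to a closed geodesic $\alpha$. It gives a forward lamination $\mu_\alpha^+$ with $\supp\mu_\alpha^+\subset A^+(\alpha)$. By Lemma \ref{lem:attract}, for any two closed geodesics $\alpha,\beta$,
$$A^+(\alpha)\subset\supp\mu_\beta^+\subset A^+(\beta).$$
So all these sets coincide with $\Lambda^+$.

(3) By Lemma \ref{lem:fund}, an invariant geodesic lamination carries a forward or a backward measured lamination. By Lemma \ref{lem:attract}, it contains $\Lambda^+$ or $\Lambda^-$. Since $\Lambda^+$ crosses $\Lambda^-$, it also follows that the $\Pi$-orbit of each leaf of $\Lambda^+$ is dense in $\Lambda^+$.

(4) Assume $t\ge1$; the other case is symmetric. We already know that $\supp\nu\supset\Lambda^+$. Fix transverse open sets $U^+$ and $U^-$ meeting $\Lambda^+$ and $\Lambda^-$ respectively. Then $\nu(U^+)>0$, and
$$t^n\,i(\nu,c)=i(\nu,f^{-n}c)\ge\nu(U^+)\,(f^{-n}c)(U^-).$$
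Inequality \eqref{eq:localrate} for $f^{-1}$ gives $t\ge\lambda$.

(5) We first show that $f^nc$ accumulates on $\Lambda^+$ at regularly spaced times. Let $U$ be an open set meeting $\Lambda^+$. Finitely many $\Pi$-translates of $U$ cover $\K_c\cap\Lambda^+$. The rest of $\K_c$ is a compact set disjoint from $A^+(c)$, on which $f^nc$ has bounded mass for $n\ge0$. So there are $C$ and $N$, depending on $U$, with
\begin{equation}\label{eq:return}
a_n\le C\sum_{|k|\le N}(f^{n+k}c)(U)+C\qquad(n\ge0).
\end{equation}
Take $U=U^+$, and put $q_n=(f^nc)(U^+)$ and $r_m=(f^{-m}c)(U^-)$. Both sequences are unbounded, and $a_{n+m}\ge q_nr_m$ by \eqref{eq:cross}.

Fix $m>N$ with $r_m>C$. If $q_n\ge1$, then $a_{n+m}>C$. By \eqref{eq:return}, $q_{n+m+k}\ge1$ for some $|k|\le N$. So the times $n$ with $q_n\ge1$ have bounded gaps. Since $r_m$ is unbounded, there is $D$ with $\max_{|k|\le D}a_{n+k}\to\infty$. Applying \eqref{eq:return} again, for each open $U$ meeting $\Lambda^+$ we find $D_U$ such that
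\begin{equation}\label{eq:regular}
\max_{|k|\le D_U}(f^{n+k}c)(U)\to\infty\qquad(n\to\infty).
\end{equation}

Now let $L$ be the Liouville current of $Y$. The Liouville current of $f^nY$ is $L_n=f^nL$. For fixed $k$, the currents $f^kL$ and $f^kc$ are bounded with respect to $Y$ in the sense of \cite{Sar}, \cite{BS}. A box $Q$ can be covered by $O(L(Q)+1)$ boxes of $L$-measure $\log2$. Applying this to the box $\tf^{-n}Q$ gives
\begin{equation}\label{eq:qs}
L_{n+k}(Q)+(f^{n+k}c)(Q)\le C_k\big(L_n(Q)+1\big)
\end{equation}
for all $n$ and all boxes $Q$. By \eqref{eq:regular}, $L_n(Q)\to\infty$ whenever the interior of $Q$ meets $\Lambda^+$.

Let $\K_0$ be a finite union of boxes whose interiors cover $\supp\psi$, and put $T_n=L_n(\K_0)$. Since $\Lambda^+$ meets $\supp\psi$, we have $T_n\to\infty$. By Lemma \ref{lem:harnack} and \eqref{eq:qs}, the sequence $L_n/T_n$ is relatively compact. Any limit $\nu$ has $\nu(\K_0)\ge1$. Its support is $\Pi$-invariant, by \eqref{eq:qs} with $k=\pm1$.

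Let $Q^\perp$ be the box formed by the closures of the two arcs complementary to the arcs of $Q$. Bonahon's identity \cite{Bo} reads
$$e^{-L_n(Q)}+e^{-L_n(Q^\perp)}=1 .$$
So $L_n(Q)\to\infty$ along a subsequence forces $L_n(Q^\perp)\to0$ along it. Any two crossing geodesics lie in the interiors of $Q$ and $Q^\perp$ for some $Q$. Hence no leaf of $\nu$ crosses another leaf of $\nu$ or a leaf of $\Lambda^+$. Thus $\supp\nu$ is an invariant geodesic lamination that does not contain $\Lambda^-$. By (3), it contains $\Lambda^+$.
\end{proof}

\section{Appendix}

We prove the compactness statement used for Theorem \ref{thm:nielsen}. It involves no Fuchsian group.

\begin{lemma}\label{lem:conv}
Let $m$ be a Radon measure on $G$ whose support fills. Every sequence $g_n$ of orientation preserving circle homeomorphisms that preserve $m$ has a subsequence which is collapsing or converges uniformly to a homeomorphism.
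\end{lemma}

\begin{proof}
Assume that no subsequence is collapsing. The same is then true of $g_n^{-1}$. By Helly's theorem, we may assume that lifts of $g_n$ and of $g_n^{-1}$ to the real line converge pointwise to non-decreasing maps. Let $h$ be the limit of $g_n$ on the circle.

We show that $h$ is not constant on any non-degenerate arc. The same argument for $g_n^{-1}$ shows that $h$ has no jumps. So $h$ is a homeomorphism, and the convergence is uniform by monotonicity.

Suppose that $I=h^{-1}(p)$ has non-empty interior. Since the sequence is not collapsing, $I$ is an arc with distinct endpoints $a,b$. If $A\subset I$ is a compact arc, then $g_nA$ shrinks to $p$. If $B$ is a compact arc disjoint from $I$, then for large $n$ the arcs $g_nB$ lie in a compact arc $B'$ that misses $p$. The mass of $(W\setminus\{p\})\times B'$ tends to $0$ as the neighborhood $W$ shrinks to $p$. Since $g_n$ preserves $m$, it follows that
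\begin{equation}\label{eq:pencil}
m(A\times B)>0\quad\Longrightarrow\quad g_n^{-1}(p)\in A\ \text{ for all large }n .
\end{equation}

The geodesic with endpoints $a,b$ crosses a geodesic of $\supp m$. The latter has an endpoint $x$ in the interior of $I$ and an endpoint outside $\overline I$. By \eqref{eq:pencil}, $g_n^{-1}(p)\to x$. By \eqref{eq:pencil} again, the geodesics joining $I\setminus\{x\}$ to $S^1\setminus I$ have mass zero.

The geodesics crossing the geodesic with endpoints $a,x$ have positive mass. Each has an endpoint in $I$ between $a$ and $x$. By the last paragraph, for almost all of them the other endpoint lies in $I$ on the other side of $x$. So there are compact arcs $A_1,A_2\subset I\setminus\{x\}$ on opposite sides of $x$ with $m(A_1\times A_2)>0$. Let $A\subset I$ be a compact arc containing both.

For an arc $W$ with $p$ in its interior, let $\mathcal N(W)$ be the set of geodesics joining the two components of $W\setminus\{p\}$. For large $n$ it contains $g_n(A_1\times A_2)$. So $m(\mathcal N(W))\ge m(A_1\times A_2)$ for every $W$. These sets decrease to the empty set as $W$ shrinks to $p$. Therefore
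$$m(\mathcal N(W))=\infty\qquad\text{for every }W .$$

On the other hand, fix a non-degenerate compact arc $B$ disjoint from $\overline I$. Choose $W$ disjoint from $g_nB$ for all large $n$. Let $\K\subset\mathcal N(W)$ be compact. For large $n$, each geodesic of $\K$ separates $g_nA$ from $g_nB$. So $g_n^{-1}\K$ lies in the box $Q$ formed by the closures of the two components of $S^1\setminus(A\cup B)$. Thus $m(\K)\le m(Q)$ for every such $\K$, and $m(\mathcal N(W))\le m(Q)<\infty$. This is a contradiction.
\end{proof}

\end{document}
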